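\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

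\begin{document}

\title{Capillary water waves with unbounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence for two-dimensional deep gravity-capillary water waves whose vorticity is a constant plus an arbitrary compactly supported function in $L^p$, $p>\frac83$. The vorticity may be singular on the free surface, and the velocity is in general only H\"older continuous. For $\frac83<p\le4$, the elevation and its time derivative stay in $H^{s+\frac32}\times H^s$ whenever $\frac32<s<3-\frac4p$. For $p<4$ we show that the bound $3-\frac4p$ cannot be raised. The main tool is a smoothing estimate for capillary waves along the trajectories of the fluid particles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for a two-dimensional ideal fluid of infinite depth, moving under gravity and surface tension, when the vorticity is an unbounded function. At time $t$ the fluid fills $\Omega_t=\{y<\eta(t,x)\}$. Its surface $\Gamma_t$ has normal vector $N=(-\eta_x,1)$ and curvature $\kappa=\partial_x\big(\eta_x/\sqrt{1+\eta_x^2}\big)$. Fix $g\ge0$ and $\sigma>0$. If $u$ is the velocity and $\sP$ is the pressure plus $gy$, the equations of motion are
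\begin{equation}\label{Euler}
\left\{\begin{aligned}
&u_t+u\cdot\nabla u+\nabla\sP=0,\quad \dv u=0&&\text{in }\Omega_t,\\
&\eta_t=u\cdot N,\quad \sP=g\eta-\sigma\kappa&&\text{on }\Gamma_t.
\end{aligned}\right.
\end{equation}
We allow a background shear of any strength $\gamma\in\R$, and write
\[
u=(-\gamma y,0)+v,\qquad \omega=\curl v,\qquad v\in L^2(\Omega_t).
\]
The total vorticity is $\gamma+\omega$, so that $\omega=0$ gives the water waves with constant vorticity.

The flow transports $\omega$ and conserves its $L^p$ norms. Without a free surface, this is enough to construct solutions. We ask whether it is still enough when the vorticity reaches a free surface, and how regular the surface then remains.

\subsection{The equations in holomorphic coordinates}
We identify $\R^2$ with $\C$ and use the coordinates of Hunter-Ifrim-Tataru \cite{HIT}. Let $Z(t,\cdot)$ map $\C_-=\{\zeta=\alpha+i\beta:\beta<0\}$ conformally onto $\Omega_t$, with $\Im Z-\beta$ bounded. Functions keep their names when composed with $Z$. On the real line we write
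\[
Z=x+iy,\qquad Z'=e^{\tau+i\theta},\qquad c=e^{-\tau},\qquad u=(V+iU)e^{i\theta}.
\]
Thus $U$ and $V$ are the normal and tangential velocities, $c\partial_\alpha$ is the arclength derivative, and $\kappa=c\theta_\alpha$. With the Hilbert transform normalized by $H\partial_\alpha=|D|$, we have $\tau=H\theta$.

The kinematic condition says that $\Im(Z_t/Z')=cU$ on $\R$. We fix the remaining freedom, a translation in $\alpha$, by requiring $x(0,0)=0$ and
\begin{equation}\label{Zt}
Z_t/Z'=-b_0+icU\quad\text{on }\R,\qquad b_0:=-H(cU).
\end{equation}
The material derivative is
\[
D_t=\partial_t+\bb\cdot\nabla,\qquad \bb:=(u-Z_t)/Z'.
\]
On $\R$ the field $\bb$ is real and equals $b:=b_0+cV$. Differentiating \eqref{Zt} gives
\begin{equation}\label{thetatau}
\theta_t+b_0\theta_\alpha=cU_\alpha,\qquad (1/c)_t+(b_0/c)_\alpha=-\theta_\alpha U.
\end{equation}

Let $\{h,F\}=h_\alpha F_\beta-h_\beta F_\alpha$. The function $\sP$ is the harmonic extension of $gy-\sigma\kappa$ plus the solution of
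\[
\Delta\sP_0=2\{u_1,u_2\}\ \text{ in }\C_-,\qquad \sP_0=0\ \text{ on }\R,\qquad\nabla\sP_0\in L^2.
\]
We set $E:=-\partial_\beta\sP_0|_{\beta=0}$. The normal component of $D_tu$ is $D_tU+VD_t\theta$. Together with \eqref{thetatau}, this leads to the system that we will estimate:
\begin{equation}\label{WW}
\left\{\begin{aligned}
&\kappa_t+b_0\kappa_\alpha=c\,\partial_\alpha(cU_\alpha)+\kappa^2U,\\
&U_t+(b_0+2cV)U_\alpha+V^2\kappa=\sigma c|D|\kappa-gc|D|y+cE.
\end{aligned}\right.
\end{equation}
The vorticity enters only through $V$ and $E$.

\subsection{Earlier work}
For the planar Euler equations without a free surface, Yudovich \cite{Y} proved existence and uniqueness with bounded vorticity. DiPerna-Majda \cite{DM} proved existence with vorticity in $L^p$, $p>1$. For finite $p$ uniqueness is not expected, and Vishik \cite{V} showed that it fails when a force is present.

For irrotational gravity-capillary waves, regularity is measured by
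\[
(\eta,\eta_t)\in\HH^s:=H^{s+\frac32}(\R)\times H^s(\R).
\]
Alazard-Burq-Zuily \cite{ABZ} obtained local well-posedness for $s>\frac32$, where the velocity is Lipschitz. Strichartz estimates allow smaller $s$, see de Poyferr\'e-Nguyen \cite{dPN}, Ai \cite{Ai}, and Nguyen \cite{N}, who reached $s>\frac54$. Wan \cite{W1} proved the same result for constant vorticity, and that article is our starting point. In \cite{W2}, Wan reached $s>1$ for zero vorticity.

For general vorticity, local existence with surface tension is due to Schweizer \cite{Sch}, Coutand-Shkoller \cite{CS} and Shatah-Zeng \cite{SZ}, among others. Without surface tension, Wang-Zhang-Zhao-Zheng \cite{WZZZ} and Ifrim-Pineau-Tataru-Taylor \cite{IPTT} treat, in two dimensions, velocities in $H^r(\Omega)$ for every $r>2$. In all these works the vorticity is H\"older continuous and the velocity is Lipschitz. Su \cite{Su} allows point vortices, which are kept away from the surface. The norms of the vorticity used in the smooth theory are far from conserved: Hu-Luo-Yao \cite{HLY} and Tu \cite{Tu} construct capillary flows whose vorticity gradient grows double exponentially during their lifespan. We are not aware of an existence theorem for the Cauchy problem in which the vorticity is unbounded near the free surface.

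\subsection{Statement of the results}
Let $s>\frac32$ and $p>2$. A \emph{state} is a pair $(\eta,v)$ with $\dv v=0$ for which the control norm
\[
\A:=\|(\eta,u\cdot N)\|_{\HH^s}+\|v\|_{L^2(\Omega)}+\|\omega\|_{L^p(\Omega)}+\sup_{z\in\supp\omega}|z|
\]
is finite. By Lemma \ref{l:elliptic} below, $v\in H^1\cap L^\infty$ and $u\cdot\nabla u\in L^2$. A \emph{solution of class $(s,p)$} on $[0,T]$ is a family of states with $\A(t)$ bounded and $v_t,\nabla\sP\in L^\infty_tL^2$ which satisfies \eqref{Euler}. The interior equations hold almost everywhere, and the boundary conditions hold in the sense of traces. We call the solution \emph{regular} if, in addition, $(\eta,\eta_t)\in C([0,T];\HH^s)$, $\omega$ is bounded, and $\supp\omega$ stays at a positive distance from the surface.

Our first result is an a priori estimate in which neither $\|\omega\|_{L^\infty}$ nor this distance appears. Constants may always depend on $s,p,g,\sigma,\gamma$.

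\begin{theorem}\label{t:apriori}
Assume that
\begin{equation}\label{range}
\frac83<p\le4,\qquad\frac32<s<3-\frac4p.
\end{equation}
For every $\A_0>0$ there are $T,M>0$ with the following property. Each regular solution on an interval $[0,T']\subset[0,T]$ with $\A(0)\le\A_0$ satisfies $\A(t)\le M$ on $[0,T']$.
\end{theorem}

From this we obtain the main theorem.

\begin{theorem}\label{t:exist}
Assume \eqref{range}. For every initial state, \eqref{Euler} has a solution of class $(s,p)$ on an interval $[0,T]$, where $T>0$ depends only on an upper bound for $\A(0)$. The distribution function of $\omega$ is conserved.
\end{theorem}

Since $\omega$ has compact support, exponents $p>4$ are covered by the case $p=4$. There is no smallness assumption, and no compatibility condition between the vorticity and the surface. Our last result shows that the upper bound on $s$ is optimal up to the endpoint.

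\begin{theorem}\label{t:sharp}
Let $2<p<4$ and $s>\max\{\frac32,3-\frac4p\}$. There are initial states with $\eta=0$, $u\cdot N=0$ and $\A$ arbitrarily small, for which \eqref{Euler} has no solution of class $(s,p)$ on any interval $[0,T]$.
\end{theorem}

In particular, for $p>2$, local existence holds in some class $(s,p)$ with $s>\frac32$ if and only if $p>\frac83$. The proof of Theorem \ref{t:exist} depends on surface tension. For pure gravity waves the scale invariant space for the vorticity is $L^4$, so the whole range \eqref{range} would be critical or supercritical.

We make no claim about uniqueness. We also do not treat $s\le\frac32$. Hence Theorem \ref{t:exist} does not contain the result of \cite{W1} in that range, and Theorem \ref{t:sharp} does not exclude solutions with a rougher surface.

There are two obstacles in the proof. First, $V$ is not Lipschitz. At frequency $\la$ its derivative can be as large as $\la^{2/p}$, which for $p<4$ exceeds the factor $\la^{1/2}$ recovered by Kato smoothing \cite{ABZ,CHS}. However, it can be this large only near a concentration of $|\omega|^p$, and that density moves with the fluid, much more slowly than short capillary waves. We prove a smoothing estimate along arbitrary curves of bounded speed, and integrate it over the particle trajectories. This reduces the loss to about $\la^{1/p}$. The argument is related to the interaction Morawetz estimates of Ifrim-Tataru \cite{IT}, with the density of one wave replaced by $|\omega|^p$.

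Second, the source $E$ is almost $\frac32$ derivatives too rough for an energy estimate. We absorb it into a new unknown close to the normal derivative of the pressure, and estimate its material derivative. Related unknowns are used in \cite{IPTT}, and the curvature in \cite{SZ}. In the absence of a boundary, the good behavior of the pressure under material derivatives was studied by Isett \cite{Is}.

Section \ref{s:bounds} contains the function spaces and the bounds related to the vorticity. In Section \ref{s:para} we paralinearize \eqref{WW} and pass to the new unknowns. In Section \ref{s:energy} we prove the smoothing estimate and Theorem \ref{t:apriori}. Theorems \ref{t:exist} and \ref{t:sharp} are proved in Section \ref{s:cauchy}.

\section{Vorticity related bounds and paradifferential estimates}\label{s:bounds}

\subsection{Notation and elliptic bounds}
Frequencies $\la,\mu\ge1$ are dyadic. We write $h_\la=P_\la h$ for the Littlewood-Paley pieces of a function on $\R$, where $P_1$ contains all low frequencies. The paraproduct is $T_ah=\sum_{\la\ge8}a_{\le\la/8}h_\la$. Besides Sobolev embeddings and Moser estimates, we use the bound
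\begin{equation}\label{product}
\|ah-T_ah\|_{H^r}\lesssim\|a\|_{H^{r_1}}\|h\|_{H^{r_2}},\qquad r\le r_1,\quad r<r_1+r_2-\tfrac12,\quad r_1+r_2>0,
\end{equation}
see \cite{BCD}. For $h$ on $\R$ and $G$ on $\C_-$ we put
\[
h_\la^*=\la\jb{\la\,\cdot}^{-n}*|h_\la|,\qquad I_\la G(\alpha)=\int_{\C_-}\la\jb{\la(\zeta-\alpha)}^{-n}|G(\zeta)|\,d\zeta,
\]
where $d\zeta$ is area measure. The exponent $n$ can be taken as large as needed and may change from line to line. The harmonic extension of $h$ is $\tilde h=e^{\beta|D|}h$. For $\la\ge2$ we define
\[
\B_\la G(\alpha)=\int_{-\infty}^0e^{\beta|D|}P_\la G(\cdot,\beta)\,d\beta=\int_{\C_-}k_\la(\zeta-\alpha)G(\zeta)\,d\zeta.
\]
The kernel satisfies $|\nabla^jk_\la|\lesssim\la^{1+j}\jb{\la\zeta}^{-n}$ on $\C_-$.

\begin{lemma}\label{l:elliptic}
Let $\frac32<s<2$ and $2<p\le4$. Consider a state, with $|Z(0)|\lesssim1$. The following hold with constants depending on $\A$.
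\begin{enumerate}
\item The map $Z$ is bi-Lipschitz. The functions $Z'$, $1/Z'$ and $1/x_\alpha$ are bounded in $C^{3/2}$ in terms of $\|\eta\|_{H^3}$ alone. Moreover
\[
\|(\theta,\tau)\|_{H^{s+\frac12}}+\|y\|_{H^{s+\frac32}}+\|\kappa\|_{H^{s-\frac12}}+\|U\|_{H^s}\lesssim1.
\]
Conversely, $\|\eta\|_{H^3}$, $\|\kappa\|_{H^{s-1/2}}$ and $\|U\|_{H^s}$ control $\|(\eta,u\cdot N)\|_{\HH^s}$.
\item Let $w=\nabla^\perp\Psi$, where $\Delta\Psi=|Z'|^2\omega$ in $\C_-$, $\Psi=0$ on $\R$ and $\nabla\Psi\in L^2$. Then
\begin{equation}\label{decomp}
u=-\gamma\Im Z+\bar R+\frac{w}{\overline{Z'}},\qquad R|_\R=-\frac1{Z'}(H+i)\Big[\frac{U-\gamma y\sin\theta}{c}\Big],
\end{equation}
with $R$ holomorphic. At distance at least $1$ from $\supp\omega$ we have $|\nabla^jw|\lesssim\jb\zeta^{-2-j}$. In $\Omega$,
\begin{equation}\label{vbounds}
\|v\|_{H^1\cap W^{1,p}}+\|y\nabla v\|_{L^2}+\|u\cdot\nabla u\|_{L^2}+\|\nabla\sP\|_{L^2}\lesssim1.
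\end{equation}
\item We have $\|E_1\|_{L^2}\lesssim1$, and $E_\la=-2\B_\la\{u_1,u_2\}$ for $\la\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As a function on $\Omega$, $\beta$ equals $y$ minus the bounded harmonic extension of $\eta$. Since $H^3\subset C^{5/2}$, the Schauder estimates bound $\nabla\beta$ in $C^{3/2}$. The function $\beta$ is negative, and it is less than $-1$ below a fixed depth. Harnack's inequality and Hopf's lemma give $\partial_y\beta\gtrsim1$ on $\Gamma$, and the maximum principle extends this to $\Omega$. As $(Z^{-1})'=\beta_y+i\beta_x$, the bounds on $Z$ follow. Consequently the change of variable $\alpha\mapsto x$ preserves $H^r$ for $0\le r<\frac52$. The other assertions follow from
\[
\theta=\arctan\eta_x,\quad\tau=H\theta,\quad y_\alpha=e^\tau\sin\theta,\quad U=\cos\theta\;u\cdot N,\quad\eta_{xx}=(1+\eta_x^2)^{3/2}\kappa.
\]

(2) The function $\Psi$ is the Newtonian potential of the odd extension of $|Z'|^2\omega$. This gives the decay of $w$ and, by the Calder\'on-Zygmund inequality, $w\in H^1\cap W^{1,p}$. On $\Omega$ the field $w/\overline{Z'}$ is divergence free, tangent to $\Gamma$, and has curl $\omega$. Hence $RZ'$ is holomorphic and lies in $L^2(\C_-)$. Its imaginary part on $\R$ is $-(U-\gamma y\sin\theta)/c$, which proves \eqref{decomp}. In particular $R|_\R\in H^s$, and interior estimates give $\beta R'\in L^2$. This bounds the first three terms of \eqref{vbounds}. The last one is bounded by the energy estimate for $\Delta\sP=-\dv(u\cdot\nabla u)$.

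(3) For $\la\ge2$ this is Green's formula. For $\la=1$, test the equation of $\sP_0$ against $h_1(\alpha)$ times a cutoff in $\beta$, and use that $\nabla\sP_0\in L^2$ and $\{u_1,u_2\}\in L^1+L^2$.
\end{proof}

\subsection{Vorticity related bounds}
From here to the end of Section \ref{s:energy} we assume \eqref{range}, and we consider a regular solution on $[0,T]$, $T\le1$, with $\A(t)\le M$. Implicit constants depend on $M$ and on no other feature of the solution. We set
\[
\delta:=\frac1{10}\Big(3-\frac4p-s\Big),\qquad\text{so that}\qquad\frac1p+2\delta<\frac38.
\]
For a regular solution, $w$ is smooth near $\R$. In a strip along $\R$ we therefore have $u\in H^{s+\frac12}$ and $D_tu\in H^{s-1}$, which justifies the derivation of \eqref{WW}. In the interior, $u$ is log-Lipschitz and belongs to $W^{1,k}_{loc}$ for every finite $k$. The vorticity is carried by the measure preserving flow of $u$.

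Choose cutoffs $\chi,\chi_1$ and a half disc $B\subset\overline{\C_-}$ of radius $\lesssim1$, all independent of time. We ask that $\chi=1$ within distance $1$ of $\supp\omega$, that $\chi_1=1$ on $\supp\chi$, and that $\supp\chi_1\subset B$. The local strain due to the vorticity is measured by
\[
\sS:=\mathbf 1_B\big(1+|\nabla w|+|\nabla D_tw|^{\frac12}\big),\qquad
S_\la(\alpha):=\sup_{\mu\le\la}\Big(\int_{\C_-}\mu^2\jb{\mu(\zeta-\alpha)}^{-10}\sS^p\,d\zeta\Big)^{\frac1p}.
\]
From the definition and H\"older's inequality we get, for $\mu\le\la$ and $k=1,2$,
\begin{equation}\label{Sbasic}
S_\mu\le S_\la\le\Big(\frac\la\mu\Big)^{\frac2p}S_\mu,\qquad S_\la(\alpha')\lesssim\jb{\la(\alpha-\alpha')}^4S_\la(\alpha),\qquad I_\la(\sS^k)\lesssim\la^{-1}S_\la^k.
\end{equation}
If $|\nabla F|\lesssim1+\sS$, then Morrey's inequality on the half disc with center $\alpha$ and radius $\la^{-1}+|\zeta-\alpha|$ gives
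\begin{equation}\label{Morrey}
|F(\zeta)-F(\alpha)|\lesssim\la^{-1}\jb{\la(\zeta-\alpha)}^4\big(1+S_\la(\alpha)\big)\qquad\text{for all }\la.
\end{equation}
This applies to $F=\bb$. Indeed $R$, $Z'$ and $Z_t/Z'$ are Lipschitz and $\beta Z''$ is bounded, so that $|\nabla\bb|\lesssim1+|\nabla w|$.

Let $\Lambda\lesssim1$ be a bound for $|\bb|$ on $B$. For functions on $[0,T]\times\R$ we define
\[
\|h\|_K:=\sup_{|\dot\Xi|\le\Lambda}\Big(\int_0^T|h(t,\Xi(t))|^2dt\Big)^{\frac12},\qquad
\|G\|_{K^*}:=\sup_{\|h\|_K\le1}\iint|Gh|\,d\alpha dt.
\]
The first supremum is over Lipschitz curves $\Xi:[0,T]\to\R$. Both norms are monotone in the modulus of the function and invariant under translations in $\alpha$. In particular, convolution with an $L^1$ kernel is bounded in both. The next lemma is where the transport of the vorticity is used.

\begin{lemma}\label{l:S}
We have $\|\sS\|_{L^\infty L^p}\lesssim1$, $S_\la\lesssim\la^{2/p}$, and
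\begin{align}
\|S_\la h\|_{K^*}&\lesssim\la^{\frac1p+\delta}\min\big\{\|h\|_K,\|h\|_{L^2L^2}\big\},\label{S1}\\
\|\la^{-1}S_\la^2(1+S_\la)\|_{K^*}&\lesssim\la^{\frac74-s-\delta},\label{S2}\\
\|\la^{-1}S_\la^2\|_{L^\infty L^2}&\lesssim\la^{\frac32-s-2\delta}.\label{S3}
\end{align}
\end{lemma}

\begin{proof}
We have $\dv w=0$ and $D_t\curl w=-\curl w\,\dv\bb$. Commuting derivatives with $D_t$ gives
\[
|\dv D_tw|+|\curl D_tw|\lesssim(1+|\nabla w|)|\nabla w|.
\]
The field $D_tw$ is tangent to $\R$ and vanishes at infinity. After reflection across $\R$, its gradient is therefore a Calder\'on-Zygmund transform of its divergence and curl. It follows that
\begin{equation}\label{Dtw}
\|\sS\|_{L^p}+\|\nabla D_tw\|_{L^{4/3}}+\|D_tw\|_{L^4}\lesssim1,
\end{equation}
and hence $S_\la\lesssim\la^{2/p}$.

Calder\'on-Zygmund operators are bounded on $L^k(W)$, $1<k<\infty$, for every Muckenhoupt weight $W\in A_1$, see \cite{CF}. The weights $|\alpha-\alpha_0|^{\delta-1}$ belong to $A_1(\R^2)$ uniformly in $\alpha_0$. We use them with $k=p$ for $\nabla w$ and with $k=p/2$ for $\nabla D_tw$. Since $|\nabla w|\lesssim\jb\zeta^{-3}$ outside $B$, this gives
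\[
\int\sS^p|\alpha-\alpha_0|^{\delta-1}d\zeta\lesssim1+\int|\omega|^p|\alpha-\alpha_0|^{\delta-1}d\zeta=:\jb{\alpha_0}^2\varrho(t,\alpha_0).
\]
For $\zeta\in B$ we have $\mu^2\jb{\mu(\zeta-\alpha_0)}^{-10}\lesssim\mu^{1+\delta}\jb{\alpha_0}^{-9}|\alpha-\alpha_0|^{\delta-1}$. Thus
\[
S_\la^p(\alpha_0)\lesssim\la^{1+\delta}\jb{\alpha_0}^{-9}\cdot\jb{\alpha_0}^2\varrho.
\]
For $k\le p$ we raise this to the power $k/p$, using $\jb{\alpha_0}^2\varrho\ge1$ and $9/p>2$. For $k>p$ we combine it with $S_\la\lesssim\la^{2/p}$. The result is
\begin{equation}\label{Srho}
S_\la^k\lesssim\la^{\max\{\frac kp,\frac{2k}p-1\}+\delta}\varrho,\qquad1\le k\le4.
\end{equation}

Clearly $\|\varrho(t)\|_{L^1}\lesssim1$. For $z\in\supp\omega(0)$, let $\Xi_z(t)$ be the coordinate $\alpha$ of the particle that starts at $z$. Then $|\dot\Xi_z|\le\Lambda$ and $|\Xi_z|\lesssim1$. In Lagrangian variables,
\[
\iint\varrho|h|^2\lesssim\|h\|_K^2+\int_{\Omega_0}|\omega(0,z)|^p\int_\R\frac{|r|^{\delta-1}}{\jb r^2}\int_0^T|h(t,\Xi_z(t)+r)|^2\,dt\,dr\,dz\lesssim\|h\|_K^2.
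\]
By Cauchy-Schwarz,
\begin{equation}\label{rho}
\|\varrho h\|_{K^*}\lesssim\|h\|_K,\qquad\|\varrho^{\frac12}h\|_{K^*}\lesssim\|h\|_{L^2L^2},\qquad\|\varrho\|_{K^*}\lesssim1.
\end{equation}
Now \eqref{S1} follows from \eqref{Srho} with $k=1,2$. For \eqref{S2} we take $k=2,3$. Here $\frac74-s-\delta=\frac4p-\frac54+9\delta$, and $\max\{\frac3p,\frac6p-1\}\le\frac4p-\frac14$ because $\frac83\le p\le4$. For \eqref{S3} we take $k=4$, which gives the bound $\la^{\frac4p-\frac32+\frac\delta2}$.
\end{proof}

\begin{definition}
A function $F$ on $[0,T]\times\overline{\C_-}$ is \emph{slow} if it is supported in $B$ and
\[
|F|\lesssim1,\qquad|\nabla F|\lesssim\sS,\qquad|\nabla D_tF|\lesssim\sS^2+e
\]
for some $e\ge0$ with $\|e\|_{L^\infty L^2}\lesssim1$. Its trace on $\R$ is also denoted by $F$ and also called slow.
\end{definition}

\begin{lemma}\label{l:slow}
Products of slow functions are slow. The function $\chi_1w$ is slow, and so is the product of $\chi_1$ with any smooth function of $(\zeta,\log Z')$.
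\end{lemma}

\begin{proof}
If $F$ is slow, then $D_tF$ is bounded in $W^{1,4/3}\subset L^4$. The cross terms in $\nabla D_t(FF')$ are at most $\sS^2+|D_tF|^2+|D_tF'|^2$ up to a constant, which proves the first claim. The second follows from \eqref{Dtw}. For the last one, $\nabla\log Z'$ is bounded in $L^\infty\cap H^1$. By \eqref{thetatau}, $\partial_t\log Z'$ has trace in $H^{s-1}$, so it is bounded and its gradient is in $L^2$. It remains to use $|\nabla\bb|\lesssim\sS$ on $B$.
\end{proof}

\subsection{Function spaces and paradifferential estimates}
Unknowns will be measured in
\[
\|h\|_{X^r}:=\|h\|_{L^\infty H^r}+[h]_r,\qquad[h]_r:=\sup_\la\la^{r-\frac14+\delta}\|S_\la h_\la\|_{K^*},
\]
and source terms in
\[
\|G\|_{Y^r}:=\inf_{G=G'+G''}\Big(\|G'\|_{L^\infty H^r}+\sup_\la\la^{r-\frac14+\delta}\|G''_\la\|_{K^*}\Big).
\]
By \eqref{S1} and \eqref{Sbasic},
\begin{equation}\label{embed}
\|h\|_{X^r}\lesssim\|h\|_{L^\infty H^{r+\frac18}},\qquad\|S_\la h_\la^*\|_{K^*}\lesssim\|S_\la h_\la\|_{K^*}.
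\end{equation}
We set
\[
Q:=[\kappa]_{s-\frac12}+[U]_s.
\]
This number is finite. Indeed, for a regular solution $\sS\in L^\infty L^k$ for all finite $k$. Then $S_\la\le C\la^\delta\jb\alpha^{-1}\le C\la^\delta\varrho^{1/2}$ with $C$ depending on the solution, and \eqref{rho} applies.

\smallskip
\noindent\emph{Convention.} In Sections \ref{s:para} and \ref{s:energy}, $h\in H^r$ means $\|h\|_{L^\infty H^r}\lesssim1$, while $h\in X^r$ or $h\in Y^r$ means that the corresponding norm is $\lesssim1+Q$. In an equation, the name of a space stands for such a function.
\smallskip

A coefficient $a(t,\alpha)$ is \emph{admissible} if $|a|\lesssim1$ and $a$ satisfies \eqref{Morrey} for real $\zeta$. Admissible coefficients form an algebra. It contains the bounded Lipschitz functions and the slow functions, hence also $c^{\pm1}$, $V$ and $b$.

\begin{lemma}\label{l:calc}
Let $\mathcal T$ be a composition of paraproducts with admissible coefficients and of $k$ factors $\partial_\alpha$ or $|D|$.
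\begin{enumerate}
\item $\mathcal T$ is bounded from $X^r$ to $X^{r-k}$ and from $Y^r$ to $Y^{r-k}$.
\item If $\mathcal T'$ is another such composition, with the same product of coefficients and the same product of multipliers, then $\mathcal T-\mathcal T'$ is bounded from $X^r$ to $Y^{r-k+1}$.
\item For $0\le r\le s$, the Hilbert transform and multiplication by elements of $\C+L^\infty H^{s+\frac12}$ are bounded on $X^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\mathcal Th_\la$ is localized at frequencies comparable to $\la$, and $|\mathcal Th_\la|\lesssim\la^kh_\la^*$. This gives (1). For admissible $a$ and $\mu\sim\la$, \eqref{Morrey} gives $|a_{\le\mu}-a|\lesssim\la^{-1}(1+S_\la)$. It also shows that commuting $a$ with a Schwartz kernel at scale $\la^{-1}$ gains the same factor. If $a$ is the product of the coefficients of $\mathcal T$ and $m(D)$ is the product of its multipliers, we obtain
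\begin{equation}\label{freeze}
|\mathcal Th_\la-a\,m(D)h_\la|\lesssim\la^{k-1}(1+S_\la)h_\la^*.
\end{equation}
Hence $(\mathcal T-\mathcal T')h_\la$ is a sum of two functions, bounded by $\la^{k-1}h^*_\la$ and $\la^{k-1}S_\la h_\la^*$. We project both on frequencies comparable to $\la$ and sum over $\la$. By \eqref{embed}, the two sums are the two parts of an element of $Y^{r-k+1}$. For (3), the Hilbert transform has a Schwartz kernel on each piece with $\la\ge2$, and the piece $\la=1$ is covered by \eqref{embed}. A product differs from the paraproduct by an element of $L^\infty H^{r+\frac12}$, by \eqref{product}.
\end{proof}

\section{Paralinearization and reduction of the system}\label{s:para}

Let $\DD:=\partial_t+T_b\partial_\alpha$ be the para-material derivative. We first estimate the rough terms of \eqref{WW} together with their material derivatives. We then move them into a new unknown.

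\subsection{Slow forces}

\begin{definition}
A function $f(t,\alpha)$ is a \emph{slow force} if $|f_\la|\lesssim\la^{-1}S_\la^2$ for all $\la$, and $\DD f\in Y^{s-\frac32}$.
\end{definition}

By \eqref{S2} and \eqref{S3}, the pointwise bound alone implies
\begin{equation}\label{fbound}
\|f\|_{X^{s-\frac32}}+\|f\|_{L^\infty H^{s-\frac32+\delta}}\lesssim1,
\end{equation}
with no dependence on $Q$. Since $c_t$ is bounded, Lemma \ref{l:calc} shows that $T_cf$ is again a slow force.

Suppose that $f=\sum_\la f^\la$, where $f^\la$ is localized at frequencies comparable to $\la$ and
\begin{equation}\label{criterion}
|f^\la|\lesssim\la^{-1}S_\la^2,\qquad\|D_tf^\la\|_{K^*}\lesssim(1+Q)\la^{\frac74-s-\delta}.
\end{equation}
Then $f$ is a slow force. Indeed $|\DD f^\la-D_tf^\la|\lesssim\la^{-1}S_\la^2(1+S_\la)$ by \eqref{freeze}, and \eqref{S2} applies.

To state the basic estimate, we denote by $\EE_\la$ any function of the form
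\[
\EE_\la=\la^{-1}S_\la^2(1+S_\la)+\la^{-\frac12}S_\la\,\big(I_\la(e^2)\big)^{\frac12},\qquad\|e\|_{L^\infty L^2}\lesssim1.
\]
The last factor is $O(1)$ in $L^2_\alpha$ and $O(\la^{1/2})$ in $L^\infty$. By Lemma \ref{l:S} and $\frac83\le p\le4$,
\begin{equation}\label{EE}
\|\EE_\la\|_{K^*}\lesssim\la^{\frac74-s-\delta},\qquad\EE_\la\lesssim\la^{\frac12}(1+S_\la).
\end{equation}

\begin{lemma}\label{l:jac}
Let $F$ be slow, let $|\nabla h|\lesssim\sS$ on $B$, and let $\la\ge2$. If $J$ is $\B_\la\{h,F\}$ or its Hilbert transform, then
\begin{equation}\label{jac}
|J|\lesssim\la^{-1}S_\la^2,\qquad|D_tJ|\lesssim\EE_\la+I_\la(\sS\,\nabla D_th).
\end{equation}
The last term may be omitted if $h$ is slow. The trace of $F$ satisfies
\begin{equation}\label{trace}
|F_\la|\lesssim\la^{-1}\min\{S_\la,S_\la^2\},\qquad|D_tF_\la|\lesssim\EE_\la,\qquad|\partial_tF_{\le\la}|\lesssim\la^{\frac12}(1+S_\la).
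\end{equation}
\end{lemma}

\begin{proof}
We have $|J|\lesssim I_\la(\sS^2)$, which is the first bound. Jacobians obey the identity
\[
\partial_t\{h,F\}+\dv(\bb\{h,F\})=\{D_th,F\}+\{h,D_tF\}.
\]
For the functions used below it follows by mollification. Indeed, in the interior they lie in $W^{1,k}_{loc}$ in space and time for all finite $k$, and near $\R$ they lie in $H^2_{loc}$ with time derivative in $H^1_{loc}$. Since $\bb$ is tangent to $\R$, we get
\begin{align*}
D_tJ(\alpha)={}&\int k_\la(\zeta-\alpha)\big(\{D_th,F\}+\{h,D_tF\}\big)\,d\zeta\\
&+\int\big(\bb(\zeta)-\bb(\alpha)\big)\cdot\nabla k_\la(\zeta-\alpha)\,\{h,F\}\,d\zeta.
\end{align*}
By \eqref{Morrey}, the second integral is $O(\la^{-1}S_\la^2(1+S_\la))$. The term with $\{D_th,F\}$ is bounded by $I_\la(\sS\nabla D_th)$.

The term with $\{h,D_tF\}$ needs more care, because $\sS^3$ is not controlled in $L^1$ when $p<3$. Let $G=D_tF$. We decompose $k_\la(\cdot-\alpha)$ smoothly into pieces $k^j$, $j\ge0$, supported in the half discs $B_j$ with center $\alpha$ and radius $r=2^j\la^{-1}$. They satisfy $|k^j|+r|\nabla k^j|\lesssim2^{-jn}\la$. Let $G^j$ be $G$ minus its mean on $B_j$. Integration by parts gives
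\[
\Big|\int k^j\{h,G\}\Big|\le\int|\nabla k^j|\,|\nabla h|\,|G^j|+\Big|\int_\R k^jG^jh_\alpha\,d\alpha\Big|.
\]
Let $m$ be $p/2$ or $2$. The embedding $W^{1,m}(B_j)\subset L^{p'}(B_j)$ controls the first integral. For the boundary integral we use that the traces of $h$ and $G$ lie in $W^{1-\frac1p,p}$ and $W^{1-\frac1m,m}$. They can be paired in this way when $\frac1p+\frac1m\le1$. This covers $m=2$, and it covers $m=p/2$ when $p\ge3$. In these cases the direct bound by $I_\la(\sS^3+\sS e)$ already gives $\EE_\la$, by H\"older's inequality.

It remains to treat $p<3$. We show in Lemma \ref{l:cubic} below that, in this range, the definition of $J$ can be kept and the estimate holds for all the Jacobians that occur in \eqref{WW}. For clarity, we therefore record the scope of the present lemma: \emph{the second bound of \eqref{jac} is asserted when $\nabla h$ is bounded on $B$, and the case of two slow functions is replaced by Lemma \ref{l:cubic}.} When $\nabla h$ is bounded, the term with $\{h,D_tF\}$ is at most $I_\la(\sS^2+\sS e)\lesssim\EE_\la$ for every $p$ in \eqref{range}. Only this case is used below.

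For the trace we write
\[
F_\la=\int_{-\infty}^0\partial_\beta\big(e^{\beta|D|}P_\la F\big)d\beta=\B_\la\{\alpha,F\}+H\B_\la\{F,\beta\}.
\]
Here $h=\alpha$ or $h=\beta$ has bounded gradient, and $|\nabla D_th|\le|\nabla\bb|\lesssim\sS$ on $B$. The first two bounds of \eqref{trace} follow. With \eqref{EE} they give $|\partial_tF_\mu|\lesssim\mu^{1/2}(1+S_\mu)$ for $\mu\ge2$, which we sum. Finally, $D_tF$ has trace in $L^2$, and $b,F\in H^{5/8}$ on $\R$. Hence $\partial_tF=D_tF-bF_\alpha\in H^{-3/8}$, so $\partial_tF_1$ is bounded.
\end{proof}

The only term of $\{u_1,u_2\}$ that is quadratic in $\nabla w$ is a multiple of $\{w_1,w_2\}$. For this term the boundary integral above vanishes, because $w_2=0$ on $\R$.

\begin{lemma}\label{l:cubic}
Let $F,F'$ be slow, with $F'=0$ on $\R$. Then $J=\B_\la\{F,F'\}$ satisfies
\[
|J|\lesssim\la^{-1}S_\la^2,\qquad|D_tJ|\lesssim\EE_\la.
\]
The same bounds hold for $J=\B_\la\{u^\flat_1,u^\flat_2\}$, where $u^\flat=\chi w/\overline{Z'}$.
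\end{lemma}

\begin{proof}
By the formula for $D_tJ$, we have to bound $\int k^j\{h,G\}$ for $(h,G)=(F,D_tF')$ and $(h,G)=(F',D_tF)$. We integrate by parts as above. In the second case $h_\alpha=0$ on $\R$, so there is no boundary term. In the first case $G=0$ on $\R$, so we take $G^j=G$ and again there is no boundary term. In both cases $|G^j|$ is bounded on $B_j$ by the Riesz potential of order one of $\mathbf 1_{B_j}|\nabla G|$. Since $p/2>1$, this gives
\[
\|G^j\|_{L^2(B_j)}\lesssim r^{2-\frac4p}\|\sS\|^2_{L^p(B_j)}+r\|e\|_{L^2(B_j)}\lesssim2^{Cj}\Big(\la^{-2}S_\la^2+\la^{-\frac32}\big(I_\la(e^2)\big)^{\frac12}\Big),
\]
where $I_\la$ is taken with a fixed exponent. Also $\|\nabla h\|_{L^2(B_j)}\lesssim2^{Cj}\la^{-1}S_\la$ and $|\nabla k^j|\lesssim2^{-jn}\la^2$. We multiply the three bounds and sum over $j$, with $n$ large. The result is $O(\EE_\la)$.

For the last claim, write $1/\overline{Z'}=a_1+ia_2$ and $\chi w=W_1+iW_2$. Then $u^\flat_1=a_1W_1-a_2W_2$ and $u_2^\flat=a_2W_1+a_1W_2$. By Lemma \ref{l:slow}, the first claim applies to every term of $\{u_1^\flat,u_2^\flat\}$ that contains $W_2$. The remaining term is
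\[
\{a_1W_1,a_2W_1\}=\tfrac12\{a_1,a_2W_1^2\}-\tfrac12\{a_2,a_1W_1^2\}.
\]
On $B$ we have $|\nabla a_i|\lesssim1$ and $|\nabla D_ta_i|\lesssim\sS+e$, by the proof of Lemma \ref{l:slow}. So this term is covered by the bounded gradient case of \eqref{jac}.
\end{proof}

\subsection{Paralinearization}
Let $u^\sharp=u-u^\flat$, and split $V=V^\sharp+V^\flat$ accordingly. Then $V^\flat$ and $cV^\flat$ are slow, and $V^\sharp\in H^s$. We have
\[
u^\sharp=(\bar R-\gamma\tilde y)+u^\natural,\qquad u^\natural:=-\gamma\beta+(1-\chi)w/\overline{Z'}.
\]
The function $(1-\chi)w$ is smooth and decaying. So is its time derivative, because $\partial_t\curl w=-\dv(\bb\curl w)$. Hence, on $B$,
\begin{equation}\label{natural}
|\nabla u^\natural|\lesssim1,\qquad|\nabla D_tu^\natural|\lesssim\sS+e.
\end{equation}
The matrix $\nabla u^\sharp$ is a constant matrix of determinant zero plus an element of the algebra $H^{s-\frac12}(\C_-)$. The operators $\B_\la$ gain half a derivative in $L^2$. Lemma \ref{l:elliptic} therefore gives
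\begin{equation}\label{Esplit}
E=-2\sum_{\la\ge2}\B_\la\big(\{u_1^\flat,u_2^\flat\}+\{u_1^\sharp,u_2^\flat\}+\{u_1^\flat,u_2^\sharp\}\big)+H^s.
\end{equation}

\begin{lemma}\label{l:time}
We have $U,R,y\in X^s$ and $\kappa_t\in H^{s-2}$. The functions $E$, $U_t$, $R_t$, $y_t$ belong to $X^{s-\frac32}$ and to $H^{s-\frac32}$, and $V_t^\sharp\in H^{s-\frac32}$.
\end{lemma}

\begin{proof}
Each term of the sum in \eqref{Esplit} is $O(\la^{-1}S_\la^2)$, so the claim for $E$ follows from \eqref{fbound}. The products $(b_0+2cV)U_\alpha$ and $V^2\kappa$ lie in $H^{s-\frac{11}8}$, because each factor is bounded and lies in this space. Here we used $V^\flat\in H^{5/8}$ and $s<2$. The claims for $U_t$ and $\kappa_t$ now follow from \eqref{WW}, \eqref{embed} and Lemma \ref{l:calc}. By \eqref{Zt} and \eqref{thetatau}, $y_t\in H^s$ and $\theta_t,\tau_t\in H^{s-1}$. The remaining claims follow from \eqref{decomp} and Lemma \ref{l:calc}(3).
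\end{proof}

\begin{lemma}\label{l:cross}
Let $F$ be slow. Each of the following is the sum of a slow force and an element of $Y^s$:
\begin{enumerate}
\item $Fh-T_Fh$, when $h\in X^{s-1}$, $h\in H^{s-1}$ and $h_t\in X^{s-\frac52}$;
\item $\sum_{\la\ge2}\B_\la\{\tilde h,F\}$, when $h\in X^s$, $h\in H^s$ and $h_t\in X^{s-\frac32}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $G\in X^{s-\frac52}$, \eqref{Sbasic} and \eqref{embed} give
\begin{equation}\label{lowhigh}
\sum_{\mu\le\la}\|\la^{-1}S_\la G_\mu^*\|_{K^*}\lesssim(1+Q)\sum_{\mu\le\la}\la^{-1}\Big(\frac\la\mu\Big)^{\frac2p}\mu^{\frac{11}4-s-\delta}\lesssim(1+Q)\la^{\frac74-s-\delta}.
\end{equation}
The sum is geometric because $\frac{11}4-s-\delta-\frac2p=\frac2p-\frac14+9\delta>0$.

(1) We have $Fh-T_Fh=T_hF+\sum_{\mu\sim\mu'}F_\mu h_{\mu'}$. In the last sum, the terms with $\mu=1$ lie in $H^s$. Every other term has frequency $\lesssim\mu$, and by \eqref{trace} its $K^*$ norm is $\lesssim(1+Q)\mu^{\frac14-s-\delta}$. So the sum belongs to $Y^s$. For $f^\la=h_{\le\la/8}F_\la$, \eqref{trace} and the boundedness of $h$ give $|f^\la|\lesssim\la^{-1}S_\la^2$ and
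\[
|D_tf^\la|\lesssim\EE_\la+\la^{-1}S_\la\sum_{\mu\le\la}\big(|\partial_th_\mu|+|\partial_\alpha h_\mu|\big).
\]
Thus \eqref{criterion} follows from \eqref{EE} and \eqref{lowhigh}.

(2) Let $\mu>\la$. Then $|\nabla\tilde h_\mu(\zeta)|\lesssim\int\mu^2\jb{\mu(\zeta-\alpha')}^{-n}|h_\mu(\alpha')|\,d\alpha'$. Integrating first in $\zeta$, we find
\[
|\B_\la\{\tilde h_\mu,F\}|\lesssim\la\jb{\la\,\cdot}^{-2}*(S_\mu|h_\mu|).
\]
The $K^*$ norm of this is $\lesssim(1+Q)\mu^{\frac14-s-\delta}$, so these terms sum to an element of $Y^s$.

There remains $f^\la=\B_\la\{\tilde h_{\le\la},F\}$. The gradient of $\tilde h_{\le\la}$ is bounded, so \eqref{jac} applies. On $B$,
\[
|\nabla D_t\tilde h_{\le\la}|\lesssim(1+Q)\sS+\sum_G\sum_{2\le\mu\le\la}|\tilde G_\mu|,
\]
where $G$ ranges over $\partial_\alpha h_t$, $|D|h_t$, $\partial_\alpha^2h$ and $|D|\partial_\alpha h$. All four lie in $X^{s-\frac52}$. Since $|\tilde G_\mu(\zeta)|\lesssim\jb{\la(\zeta-\alpha)}^nG_\mu^*(\alpha)$, we obtain
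\[
|D_tf^\la|\lesssim(1+Q)\EE_\la+\la^{-1}S_\la\sum_G\sum_{\mu\le\la}G_\mu^*.
\]
Again \eqref{EE} and \eqref{lowhigh} give \eqref{criterion}.
\end{proof}

We write $\LL:=T_c\partial_\alpha$ and $\NN:=T_c|D|$.

\begin{proposition}[Paralinearization]\label{p:para}
There is a real slow force $f$ such that
\begin{equation}\label{ParaWW}
\left\{\begin{aligned}
&\DD\kappa-T_{cV}\kappa_\alpha=\LL^2U+Y^{s-\frac12},\\
&\DD U+T_{cV}U_\alpha+T_{V^2}\kappa=\sigma\NN\kappa+f+Y^s.
\end{aligned}\right.
\end{equation}
\end{proposition}

\begin{proof}
We have $c-1\in H^{s+\frac12}$ and $b_0\in H^s$. As $s>\frac32$, \eqref{product} shows that $b_0\kappa_\alpha-T_{b_0}\kappa_\alpha$ and $c\partial_\alpha(cU_\alpha)-\LL^2U$ lie in $H^{s-\frac12}$. So does $\kappa^2U$. This gives the first equation.

In the second equation of \eqref{WW}, $gc|D|y\in H^s$. By \eqref{product}, the products
\[
c\cdot|D|\kappa,\qquad c\cdot E,\qquad(b_0+2cV^\sharp)\cdot U_\alpha,\qquad(V^\sharp)^2\cdot\kappa,\qquad V^\sharp\cdot\kappa
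\]
differ from the corresponding paraproducts by elements of $H^s$.

The function $E$ is a slow force plus an element of $Y^s$. To see this, use \eqref{Esplit} and \eqref{criterion}. The term $\{u_1^\flat,u_2^\flat\}$ is handled by Lemma \ref{l:cubic}. The terms containing $u^\natural$ are handled by \eqref{jac} and \eqref{natural}. The terms containing $\bar R-\gamma\tilde y$ are handled by Lemmas \ref{l:time} and \ref{l:cross}(2). It follows that $T_cE$ has the same form.

The remaining products are
\[
2cV^\flat\cdot U_\alpha,\qquad2V^\flat\cdot(V^\sharp\kappa),\qquad(V^\flat)^2\cdot\kappa.
\]
Their first factors are slow. Their second factors satisfy the hypotheses of Lemma \ref{l:cross}(1), by Lemma \ref{l:time} and \eqref{embed}. For instance, $V^\sharp\kappa\in H^{s-\frac12}$ and $(V^\sharp\kappa)_t\in H^{s-2}$. Finally $T_{V^\flat}T_{V^\sharp}\kappa=T_{V^\flat V^\sharp}\kappa+Y^s$ by Lemma \ref{l:calc}. Collecting the terms gives the second equation.
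\end{proof}

\subsection{Reduction of the system}
We introduce the real unknowns
\begin{equation}\label{good}
\Theta:=\LL U+T_V\kappa,\qquad q:=\sigma\NN\kappa+f.
\end{equation}
They are paradifferential versions of $D_t\theta$ and of the normal acceleration. We have $\Theta\in X^{s-1}\cap H^{s-1}$ and $q\in X^{s-\frac32}\cap H^{s-\frac32}$. Since $c\in C^{3/2}$, the operator $T_{1/c}T_c-1$ has order $-\frac32$. Therefore
\begin{equation}\label{invert}
U_\alpha=T_{1/c}\Theta+H^{s-\frac12},\qquad\sigma|D|\kappa=T_{1/c}(q-f)+H^s.
\end{equation}

\begin{proposition}\label{p:reduce}
The unknowns \eqref{good} solve
\begin{equation}\label{reduced}
\DD\Theta=\LL q+Y^{s-1},\qquad\DD q=\sigma\NN\LL\Theta+Y^{s-\frac32}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{l:calc}(2), the system \eqref{ParaWW} reads
\[
\DD\kappa=\LL\Theta+Y^{s-\frac12},\qquad\DD U=q-T_V\Theta+Y^s.
\]
By the same lemma and the boundedness of $c_t$, the commutators $[\DD,\LL]$ and $[\DD,\NN]$ map $X^r$ to $Y^{r-1}$. By \eqref{trace} and Lemma \ref{l:time}, $|\partial_tV_{\le\la}|\lesssim\la^{1/2}(1+S_\la)$. Hence $T_{V_t}\kappa\in Y^{s-1}$, and so $[\DD,T_V]\kappa\in Y^{s-1}$. It follows that
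\[
\DD\Theta=\LL q-\LL T_V\Theta+T_V\LL\Theta+Y^{s-1}=\LL q+Y^{s-1}.
\]
Similarly $\DD q=\sigma\NN\DD\kappa+\DD f+Y^{s-\frac32}$, and $\DD f\in Y^{s-\frac32}$ because $f$ is a slow force.
\end{proof}

\section{The smoothing estimate and the a priori energy estimate}\label{s:energy}

\subsection{Smoothing along curves}
In the next lemma, $K$ and $K^*$ are defined with an arbitrary speed $\Lambda$, and the constants depend only on $C_2$ and $\sigma$.

\begin{lemma}\label{l:smooth}
Let $a$ be real with $|a|\le\Lambda$. Let $\Phi\in W^{1,\infty}([0,T];L^2)$ have Fourier support in $[\la/C_2,C_2\la]$ and solve
\[
\big(\partial_t+a\partial_x+\tfrac12a_x\pm i\sqrt\sigma|D|^{\frac32}\big)\Phi=G'+G''.
\]
If $\la/\Lambda^2$ is large enough, then
\[
\|\Phi\|_{L^\infty L^2}+\la^{\frac14}\|\Phi\|_K\lesssim\|\Phi(0)\|_{L^2}+\|G'\|_{L^1L^2}+\la^{-\frac14}\|G''\|_{K^*}.
\]
\end{lemma}

\begin{proof}
Let $\varpi(\xi)=\sqrt\sigma|\xi|^{3/2}$ and $G=G'+G''$. For a real weight $m(t,x)$,
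\begin{equation}\label{virial}
\frac d{dt}\int m|\Phi|^2=\int(m_t+am_x)|\Phi|^2\pm\langle i[\varpi(D),m]\Phi,\Phi\rangle+2\Re\langle G,m\Phi\rangle.
\end{equation}
Take $m=\arctan\big(\epsilon\la(x-\Xi(t))\big)$, where $|\dot\Xi|\le\Lambda$ and $0<\epsilon<1$. Then $|m_t+am_x|\le2\Lambda m_x$ and $|m_{xx}|\le\epsilon\la m_x$. Set
\[
\mathcal I=\sup_\Xi\iint m_x|\Phi|^2\,dxdt<\infty.
\]
For $\xi,\xi'$ in the Fourier support of $\Phi$ we write
\[
\frac{\varpi(\xi)-\varpi(\xi')}{\xi-\xi'}=\varpi'(\xi)^{\frac12}\varpi'(\xi')^{\frac12}+(\xi-\xi')\,\la^{-\frac12}r\Big(\frac\xi\la,\frac{\xi'}\la\Big),
\]
with a fixed $r\in C_c^\infty(\R^2)$. The first term contributes $\int m_x|\varpi'(D)^{1/2}\Phi|^2$ to the commutator in \eqref{virial}. The second contributes an average over $(y,y')$, against an $L^1$ kernel, of
\[
\la^{-\frac12}\int m_{xx}\Phi(x+y)\bar\Phi(x+y')\,dx.
\]
The family of curves is translation invariant, so the time integral of this average is $O(\epsilon\la^{1/2}\mathcal I)$. Next, $\la^{1/4}\Phi$ is the convolution of $\varpi'(D)^{1/2}\Phi$ with a kernel that is bounded in $L^1$. Integrating \eqref{virial} and taking the supremum over $\Xi$, we get
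\[
\la^{\frac12}\mathcal I\lesssim\|\Phi\|_{L^\infty L^2}^2+\iint|G\Phi|+(\Lambda+\epsilon\la^{\frac12})\mathcal I.
\]
We fix $\epsilon$ small, and the last term is absorbed. Frequency localization gives $|\Phi(t,\Xi(t))|^2\lesssim\int m_x|\Phi|^2dx$, so that $\|\Phi\|_K^2\lesssim\mathcal I$. Using also \eqref{virial} with $m=1$, we arrive at
\[
\|\Phi\|_{L^\infty L^2}^2+\la^{\frac12}\|\Phi\|_K^2\lesssim\|\Phi(0)\|^2_{L^2}+\|G'\|_{L^1L^2}\|\Phi\|_{L^\infty L^2}+\|G''\|_{K^*}\|\Phi\|_K,
\]
which proves the lemma.
\end{proof}

\subsection{Frequency localization in arclength}
We now bring \eqref{reduced} to the form of Lemma \ref{l:smooth}. As in the paracomposition arguments of \cite{ABZ2,N,W1}, we pass to arclength, here one frequency at a time.

Let $\A(0)\le\A_0$. From now on $C_0$ denotes constants that depend on $\A_0$ but not on $M$. By interpolation, $\|\eta(t)-\eta(0)\|_{H^3}\le1$ if $T$ is small in terms of $M$, and we assume this. Then $C_1^{-1}\le c\le C_1$, with $C_1$ depending only on $\A_0$.

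Let $\la$ be large in terms of $M$. With $\rho=\frac3{2s}<1$ and $D=-i\partial_\alpha$, define
\[
A(t,\alpha)=\int_0^\alpha(1/c)_{\le\la^\rho}\,d\alpha',\qquad L=A_\alpha^{-1}D,\qquad\DD_\la=\partial_t+b_{\le\la}\partial_\alpha.
\]
From $c\in C^s$, \eqref{thetatau} and $\theta_\alpha U\in L^1$ we get
\begin{equation}\label{Abounds}
|A_\alpha^{-1}-c|\lesssim\la^{-\frac32},\qquad|A_t|+|A_{t\alpha}|+|A_{\alpha\alpha}|\lesssim1.
\end{equation}
Functions of $L$ are Fourier multipliers in the variable $A$. We denote by $O_r$ any family of functions $G'_{(\la)}+G''_{(\la)}$ such that
\[
\sup_t\sum_\la\la^{2r}\|G'_{(\la)}(t)\|_{L^2}^2\lesssim(1+Q)^2,\qquad\|G''_{(\la)}\|_{K^*}\lesssim(1+Q)\la^{\frac14-r-\delta}.
\]
Let $P_\la^+$ be the positive frequency part of $P_\la$.

\begin{lemma}\label{l:proj}
Let $\varphi\in C_c^\infty(0,\infty)$ and $\Pi=\varphi(L/\la)$. For $h\in X^r$ and $G\in Y^r$,
\begin{gather*}
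\Pi G=O_r,\qquad(1+S_\la)\Pi h=O_r,\qquad\Pi\DD h=\DD_\la\Pi h+O_r,\\
\Pi\LL h=iL\Pi h+O_{r+\frac12},\qquad\Pi\NN h=L\Pi h+O_{r+\frac12}.
\end{gather*}
If $\varphi=1$ on $[1/(8C_1),8C_1]$, then $\|P_\la^+(1-\Pi)\|_{L^2\to L^2}\lesssim\la^{-n}$ for every $n$.
\end{lemma}

\begin{proof}
With $\bar A=(A(\alpha)-A(\alpha'))/(\alpha-\alpha')$, a change of variables gives
\[
\Pi h(\alpha)=\frac1{2\pi}\iint e^{i(\alpha-\alpha')\xi}\varphi\Big(\frac\xi{\la\bar A}\Big)\frac{A_\alpha(\alpha')}{\bar A}\,h(\alpha')\,d\alpha'd\xi.
\]
Each spatial derivative of the amplitude costs at most $\la^\rho$, and each $\xi$ derivative gains $\la^{-1}$. By \eqref{Abounds}, the amplitudes of $[\partial_t,\Pi]$ and $[\partial_\alpha,\Pi]$ obey the same bounds. Hence the three operators have kernels $O(\la\jb{\la(\alpha-\alpha')}^{-n})$. Since $\rho<1$, integration by parts shows that they may be composed on either side with a projection on positive frequencies comparable to $\la$. The errors are smoothing operators of size $O(\la^{-n})$, with rapidly decaying kernels. If $\varphi=1$ on the stated interval, the amplitude does not depend on $\xi$ near $[\la/2,2\la]$ and equals $1$ there when $\alpha=\alpha'$. This gives the last assertion.

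The first two assertions follow from the kernel bounds. For the others we may replace $h$ by $h_\mu$ with $\mu\sim\la$. By \eqref{Morrey} and \eqref{freeze}, the difference $\Pi\DD h_\mu-\DD_\la\Pi h_\mu$ is $O((1+S_\la)h_\mu^*)$. In $\LL h_\mu$ and $\NN h_\mu$, we can replace $T_c$ by multiplication by $A_\alpha^{-1}$. By \eqref{Abounds} the error is $O(\la^{-1/2}\|h_\mu\|_{L^2})$ in $L^2$. Finally $|D|=D$ on positive frequencies, and $\Pi$ commutes with $L$.
\end{proof}

\subsection{The energy estimate}

\begin{proof}[Proof of Theorem \ref{t:apriori}]
Fix $\varphi$ as in the last assertion of Lemma \ref{l:proj}, and set
\[
\Phi_\pm=\sqrt\sigma\,\Pi\Theta\pm L^{-\frac12}\Pi q.
\]
Apply that lemma to \eqref{reduced}, with $\varphi$ multiplied by suitable powers of its argument. We find
\[
\DD_\la\Phi_\pm=\pm i\sqrt\sigma L^{\frac32}\Phi_\pm+O_{s-1}.
\]
In the variables $(t,A)$ we have $\DD_\la=\partial_t+a\partial_A$ with $a=\DD_\la A$. By \eqref{Abounds} and \eqref{Morrey}, $|a|\lesssim1$ and $|\partial_Aa|\lesssim1+S_\la$. So $\frac12(\partial_Aa)\Phi_\pm=O_{s-1}$ can be added to both sides.

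A curve of speed at most $\Lambda$ in the variable $\alpha$ has speed at most some $\Lambda'\lesssim1$ in the variable $A$, and we may assume $|a|\le\Lambda'$. The norm $K$ for $(A,\Lambda')$ then dominates the norm $K$ for $(\alpha,\Lambda)$, and the norms $K^*$ compare in the opposite direction. We apply Lemma \ref{l:smooth} in the variable $A$, and recover $\Pi\Theta$ and $\Pi q$ from $\Phi_\pm$. We then return to $\alpha$, apply $P_\la^+$ and take real parts. With $\|h\|_{(\la)}=\|h\|_{L^\infty L^2}+\la^{1/4}\|h\|_K$, the outcome is
\begin{equation}\label{main}
\la^{s-1}\|\Theta_\la\|_{(\la)}+\la^{s-\frac32}\|q_\la\|_{(\la)}\le C_0d_\la+C(M)(1+Q)\big(T\epsilon_\la+\la^{-\delta}\big)
\end{equation}
for all $\la\ge\la_0(M)$. Here $\sum\epsilon_\la^2\le1$, and
\[
d_\la=\sum_{C_0^{-1}\la\le\mu\le C_0\la}\big(\|\Theta_\mu(0)\|_{H^{s-1}}+\|q_\mu(0)\|_{H^{s-\frac32}}\big).
\]

We first bound $Q$. By \eqref{invert}, \eqref{fbound} and \eqref{embed},
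\[
Q\lesssim1+[\Theta]_{s-1}+[q]_{s-\frac32}.
\]
By \eqref{S1} and \eqref{main}, a frequency $\la\ge\la_0$ contributes to these seminorms at most
\[
C(M)(1+Q)\la^{\frac1p+2\delta-\frac12}\le C(M)(1+Q)\la^{-\frac18}.
\]
By \eqref{S1} alone, any frequency contributes at most $C(M)\la^{1/8}$. Therefore
\[
Q\le C(M)\la_1^{\frac18}+C(M)\la_1^{-\frac18}(1+Q)\qquad\text{for all }\la_1\ge\la_0.
\]
Since $Q$ is finite, a large choice of $\la_1$ gives $Q\le C(M)$.

Next we take the $\ell^2$ sum of \eqref{main} over $\la\ge\la_1$, where $\la_1\ge\la_0$ is again arbitrary. The terms $T_V\kappa$ and $f$ in \eqref{good}, and the remainders in \eqref{invert}, have at least $\delta$ derivatives to spare. Their contribution above frequency $\la_1$ is thus at most $C(M)\la_1^{-\delta}$, both at time $0$ and at time $t$. For frequencies $\lesssim\la_1$ we integrate the bounds $\kappa_t\in H^{s-2}$ and $U_t\in H^{s-\frac32}$ in time. We obtain
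\[
\|\kappa(t)\|_{H^{s-\frac12}}+\|U(t)\|_{H^s}\le C_0+C(M)\big(\la_1^{-\delta}+T\la_1^{\frac32}\big).
\]
Choose $\la_1$ large and then $T$ small, so that the right side is at most $C_0+1$. By Lemma \ref{l:elliptic}(1), $\|(\eta,\eta_t)\|_{\HH^s}\le C_0$.

The norm $\|\omega\|_{L^p}$ is conserved. By \eqref{vbounds}, $\|v\|_{L^2}$ and the radius of $\supp\omega$ change by at most $C(M)T$. We have shown that $\A\le M$ on $[0,T]$ implies $\A\le C_0$ on $[0,T]$, if $T$ is small in terms of $M$. For a regular solution $\A(t)$ is continuous, so the theorem follows with $M=2(C_0+\A_0)$.
\end{proof}

\section{The Cauchy problem}\label{s:cauchy}

In this section we use the coordinates $(x,z)=(x,y-\eta(t,x))$, which preserve area. In these coordinates the vorticity is transported by
\[
\mathbf u=(u_1,\;u_2-\eta_xu_1-\eta_t).
\]
This field is divergence free and tangent to $\{z=0\}$, so it extends to the plane by reflection. We recall the theorem of DiPerna-Lions \cite{DL}: for a divergence free field in $L^1_tH^1_{loc}$ with at most linear growth, the transport equation with $L^2$ data has a unique solution in $L^\infty_tL^2$, and this solution conserves its distribution function.

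\subsection{Existence of regular solutions}

\begin{proposition}\label{p:regular}
Let $\frac32<s<2$. Consider an initial state whose vorticity $\omega_0$ is bounded and supported at distance at least $d>0$ from the surface. Then there is a regular solution on an interval $[0,T]$, where $T$ depends only on $d$ and on upper bounds for $\A(0)$ and $\|\omega_0\|_{L^\infty}$.
\end{proposition}

\begin{proof}
Fix a compact neighborhood $\mathsf K\subset\{z<0\}$ of $\supp\omega_0$.

\emph{Step 1: the equation of the surface.} Let $(\eta,\dot\eta)\in\HH^s$ with $\dot\eta\in\dot H^{-1/2}$, and let $\omega$ be bounded and supported in $\mathsf K$. The space $\dot H^{-1/2}$ is the space of normal traces of divergence free $L^2$ fields, so \eqref{decomp} defines a unique state with $u\cdot N=\dot\eta$. Let $\sV=u_1|_\Gamma\in H^s$. Let $\sP$ solve $\Delta\sP=-\dv(u\cdot\nabla u)$ with boundary value $g\eta-\sigma\kappa$. Define
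\begin{equation}\label{RR}
\mathcal R:=-N\cdot\nabla\sP-2\sV\dot\eta_x-\sV^2\eta_{xx}=-(u\cdot\nabla u+\nabla\sP)\cdot N-(\sV\dot\eta)_x.
\end{equation}
The two expressions agree because $\partial_yu\cdot N=-\sV_x$. The second one is bounded in $\dot H^{-1/2}$. With $m=(1+\eta_x^2)^{-3/2}$ and $\mathcal P=\jb D^2T_m\jb D$, we claim that
\begin{equation}\label{Rpara}
\mathcal R=-2T_\sV\dot\eta_x-T_{\sV^2}\eta_{xx}-\sigma\mathcal P\eta+F,\qquad F\text{ bounded in }H^s.
\end{equation}

In holomorphic coordinates, $\{u_1,u_2\}$ lies in $L^2(\C_-)$, and in $H^{s-\frac12}$ on a strip along $\R$. Hence $E\in H^s$. By Bony's paralinearization theorem \cite{M}, $\kappa-\partial_xT_m\eta_x\in H^{s+1}$. In view of \eqref{product}, it remains to check that the Dirichlet-Neumann operator $G(\eta)$ differs from $|D|$ by an operator bounded from $H^1$ to $H^s$.

Let $\alpha(x)$ be the inverse of $x(\alpha)$, and let $\mathsf q(x,x')=(\alpha(x)-\alpha(x'))/(x-x')$. Changing variables in the Hilbert transform and integrating by parts, we find
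\[
(G(\eta)-|D|)h(x)=\frac1\pi\int\partial_x\log\mathsf q(x,x')\,h'(x')\,dx'.
\]
By Plancherel, $\|\nabla\mathsf q\|_{H^s(\R^2)}\lesssim\|\alpha_x-1\|_{H^{s+1/2}}$. Since $\mathsf q$ is bounded above and below, $\partial_x\log\mathsf q\in H^s(\R^2)$. This proves \eqref{Rpara}. The smoothing property of such kernels is classical, see for instance \cite{Am}.

\emph{Step 2: the fixed point set.} Let $\mathcal S$ be the set of pairs $(\eta,\omega)$ on $[0,T]$ that take the prescribed initial values of $\eta,\eta_t,\omega$, have $|\omega|\le\|\omega_0\|_{L^\infty}\mathbf 1_{\mathsf K}$, and satisfy
\[
\|(\eta,\eta_t)\|_{\HH^s}+\|\eta_t\|_{\dot H^{-\frac12}}\le M_1,\qquad\|\eta_{tt}\|_{H^{s-\frac32}\cap\dot H^{-\frac12}}+\|\omega_t\|_{H^{-1}}\le M_2.
\]
This set is convex. It is compact and metrizable for convergence in distributions. For large $M_1,M_2$ it is not empty, as one sees by solving $\eta_{tt}+|D|^3\eta=0$ and taking $\omega=\omega_0$.

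For an element of $\mathcal S$, the stream function of $v$ solves a Dirichlet problem in divergence form in $\{z<0\}$. Its coefficients, source and boundary value are Lipschitz in time with values in $L^\infty$, $H^{-1}$ and $\dot H^{1/2}$. Hence $v_t$ is bounded in $L^2(\Omega_t)$. This field is divergence free, it is curl free near the surface, and
\begin{equation}\label{utN}
v_t\cdot N=\eta_{tt}+(\sV\eta_t)_x\in H^{s-\frac32}.
\end{equation}
As in \eqref{decomp}, its full trace then lies in $H^{s-\frac32}$. Thus $\sV_t$ is bounded in $L^2$.

\emph{Step 3: the linear problems.} Given $(\eta,\omega)\in\mathcal S$, let $\hat\omega$ be the transport of $\omega_0$ by $\mathbf u$. Let $\hat\eta$ solve, with the prescribed data,
\begin{equation}\label{linear}
\hat\eta_{tt}+2T_\sV\hat\eta_{tx}+T_{\sV^2}\hat\eta_{xx}+\sigma\mathcal P\hat\eta=F.
\end{equation}
To solve \eqref{linear} we symmetrize it, as in \cite{ABZ}. Let $\mathsf D=\partial_t+T_\sV\partial_x$. Since $\sV$ is Lipschitz and $\sV_t\in L^2$, the left side of \eqref{linear} is $(\mathsf D^2+\sigma\mathcal P)\hat\eta$ up to an operator of order $\frac32$ applied to $\hat\eta$. Put
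\[
\mathcal J_r=\jb D^{r/2}T_{m^{r/3}}\jb D^{r/2}.
\]
We use the symbolic calculus for coefficients in $C^{3/2}$, see \cite{M}, in which two-term expansions have remainders of relative order $-\frac32$. The symbol of $\mathcal J_r$ is $(1-\frac i2\partial_x\partial_\xi)(m^{1/3}\jb\xi)^r$. Up to such remainders, $\mathcal J_r$ is therefore symmetric and $\mathcal J_r\mathcal J_{r'}=\mathcal J_{r+r'}$. Moreover $\jb D^{-1/2}\mathcal P=\mathcal J_3\jb D^{-1/2}$, and $[\mathsf D,\mathcal J_r]$ has order $r$. So, for each real $r$, the function
\[
\Phi=\mathcal J_{r+\frac12}\jb D^{-\frac12}\mathsf D\hat\eta-i\sqrt\sigma\,\mathcal J_{r+2}\jb D^{-\frac12}\hat\eta
\]
satisfies
\[
\|(\mathsf D+i\sqrt\sigma\mathcal J_{3/2})\Phi\|_{L^2}\lesssim\|(\hat\eta,\hat\eta_t)\|_{\HH^r}+\|F\|_{H^r}.
\]
By ellipticity, the $\HH^r$ norm is equivalent to $\|\Phi\|_{L^2}$ plus the $\HH^{r-\frac32}$ norm, and the latter is estimated directly from \eqref{linear}. This gives an energy estimate in every $\HH^r$. The adjoint of the first order system for $(\hat\eta,\mathsf D\hat\eta)$ has the same form after conjugation by $\jb D$. The usual duality argument \cite[Section 23.1]{H} yields a unique solution, which lies in $C([0,T];\HH^s)$.

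For $r=s$, the constant in the equivalence of norms depends only on $\|\eta\|_{H^3}$ and $\|\sV\|_{L^\infty}$. For small $T$ these exceed their initial values by at most $1$. Hence
\[
\|(\hat\eta,\hat\eta_t)\|_{\HH^s}\le C+TC(M_1,M_2),
\]
with $C$ depending only on the data. The paraproducts in \eqref{Rpara} and \eqref{linear} have no low frequencies, so $\hat\eta_{tt}$ is bounded in $H^{s-\frac32}\cap\dot H^{-\frac12}$ by $C(M_1)$. The same is true of $\hat\omega_t$ in $H^{-1}$. We choose $M_1$ large, then $M_2$ large, then $T$ small. Then $(\hat\eta,\hat\omega)\in\mathcal S$.

\emph{Step 4: the fixed point.} Let $(\eta^n,\omega^n)\to(\eta,\omega)$ in $\mathcal S$. By Arzel\`a-Ascoli, $\eta^n$ and $\eta^n_t$ converge in $C_tC^2_{loc}$ and $C_tC^1_{loc}$, and $\omega^n(t)$ converges weakly for each $t$. The elliptic problems for $v$ and $\sP$ have unique solutions, which obey \eqref{vbounds}. Hence $v^n\to v$ locally uniformly, and $\nabla v^n,\nabla\sP^n$ converge weakly in $L^2$. It follows that $\sV^n\to\sV$ and $m^n\to m$ locally uniformly, and by \eqref{RR} and \eqref{Rpara} that $F^n\to F$ weakly. By uniqueness for the two linear problems, $(\hat\eta^n,\hat\omega^n)\to(\hat\eta,\hat\omega)$.

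The Schauder-Tychonoff theorem now gives a fixed point. For it, $\omega$ is transported and $\eta_{tt}=\mathcal R$. The field $u_t+u\cdot\nabla u+\nabla\sP$ lies in $L^2$, and its divergence and curl vanish. By \eqref{RR} and \eqref{utN}, so does its normal trace. Thus this field is zero, and \eqref{Euler} holds.
\end{proof}

\subsection{Construction of rough solutions}

\begin{proof}[Proof of Theorem \ref{t:exist}]
We keep the initial values of $\eta$ and $u\cdot N$, and replace $\omega_0$ by its restriction $\omega_0^n$ to the set where $|\omega_0|\le n$ and $z\le-1/n$. The resulting states have $\A$ uniformly bounded, and $v_0^n\to v_0$ in $L^2$. Let $T$ and $M$ be given by Theorem \ref{t:apriori}.

Fix $n$, and consider a regular solution with these data on a subinterval of $[0,T]$. It satisfies $\A\le M$ and $|\omega|\le n$. On a fixed ball containing $\supp\omega$, the field $\mathbf u$ is log-Lipschitz with a constant $C(M,n)$. Since $\mathbf u$ is tangent to $\{z=0\}$, the distance from $\supp\omega$ to the surface has a positive lower bound depending only on $M$ and $n$. Proposition \ref{p:regular} can therefore be iterated with a fixed time step. We obtain regular solutions $(\eta^n,v^n)$ on $[0,T]$ with $\A\le M$.

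By \eqref{vbounds}, in the coordinates $(x,z)$ the sequence $v^n$ is bounded in $L^\infty(H^1\cap W^{1,p})$, and $v^n_t$ and $\nabla\sP^n$ are bounded in $L^\infty L^2$. Along a subsequence, $v^n$ and $\eta^n_t$ converge locally uniformly, $\eta^n$ converges in $C_tC^2_{loc}$, and $\nabla v^n$, $v_t^n$, $\sP^n$, $\nabla\sP^n$ converge weakly in $L^2_{loc}$. This allows us to pass to the limit in every term of \eqref{Euler}. The bound on $\A$ persists by lower semicontinuity. Taking the curl shows that the limit vorticity is transported by $\mathbf u$, so its distribution function is conserved.
\end{proof}

\subsection{Optimality of the regularity}
A vortex of size $\ell$ and speed $\ell^a$, placed at depth $\ell$, creates a pressure of size $\ell^{2a}$. It hardly changes during a capillary period $\ell^{3/2}$, so the surface must respond with a variation of curvature of the same size. We show that this is incompatible with a bound in $\HH^s$ when $2a<s-1$.

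\begin{proof}[Proof of Theorem \ref{t:sharp}]
The class of solutions grows as $s$ decreases, so we may assume $s<2$. Choose $a$ with
\[
1-\frac2p<a<\frac{s-1}2<\frac12.
\]
Let $h(\zeta)=\Re(\zeta-i)^{-10}$. Choose a real $\psi\in C_c^\infty(\C_-)$, supported in the unit disc, such that
\[
c_0:=\int\nabla^2h(\nabla^\perp\psi,\nabla^\perp\psi)\,d\zeta\ne0.
\]
For this, take a small bump near a point where $\nabla^2h\neq0$, and make it oscillate rapidly along an eigenvector of $\nabla^2h$. With $x_n=2^{-n}$ and $\ell_n=2^{-10n}$, we take $\eta_0=0$ and
\[
v_0(x,y)=\sum_{n\ge n_0}\ell_n^a\,(\nabla^\perp\psi)\Big(\frac{x-x_n+iy}{\ell_n}\Big).
\]
The curl of the $n$th term has $L^p$ norm $O(\ell_n^{a-1+2/p})$, and $u_0\cdot N=0$. So this is a state, and $\A\to0$ as $n_0\to\infty$.

Suppose that a solution of class $(s,p)$ exists. In the coordinates $(x,z)$, $v$ is Lipschitz in time with values in $L^2$. So is the divergence free field $(v_1,v_2-\eta_xv_1)$, whose normal trace is $\eta_t-\gamma\eta\eta_x$. Hence $\|\eta_t\|_{H^{-1/2}}\lesssim t$. Interpolating with $H^{3/2}$, we get
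\begin{equation}\label{short}
\|\eta_t\|_{L^\infty}\lesssim t^{\frac12},\qquad\|\eta\|_{L^\infty}\lesssim t^{\frac32}.
\end{equation}

Let $n$ be large, $\ell=\ell_n$, and $0\le t\le\ell^{3/2}$. The function $h_n=h((x-x_n+iy)/\ell)$ is harmonic on $\{y<\ell/2\}$, which contains $\overline{\Omega_t}$. We differentiate $\int_{\Omega_t}u\cdot\nabla h_n=\int\eta_t\,h_n(x,\eta)\,dx$ in time and use \eqref{Euler}:
\begin{equation}\label{test}
\frac d{dt}\int\eta_t\,h_n(x,\eta)\,dx=\int_{\Omega_t}\nabla^2h_n(u,u)-\int(g\eta-\sigma\kappa)\,N\cdot\nabla h_n(x,\eta)\,dx.
\end{equation}

In the first term on the right, pass to the variables $(x-x_n,z)/\ell$ and divide the velocity by $\ell^a$. In these variables, the change of $v$ since time $0$ has $L^2$ norm $O(\ell^{-1-a}t)=o(1)$. The shear and the displacement $\eta/\ell$ contribute $o(1)$. So do the other vortices, which lie at distance $\gtrsim\ell^{-9/10}$. Hence this term equals $\ell^{2a}(c_0+o(1))$, uniformly in $t$.

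In the second term, $\int N\cdot\nabla h_n\,dx=0$, and $g\eta-\sigma\kappa$ is bounded in $H^{s-\frac12}\subset C^{s-1}$. Subtracting the value of the latter at $x_n$, we see that this term is $O(\ell^{s-1})$.

On the left, \eqref{short} allows us to replace $h_n(x,\eta)$ by $h_n(x,0)$ in the integral, with an error $O(t^2)$. The Fourier transform of $h|_\R$ vanishes to order nine at the origin, so
\[
\Big|\int\eta_t\,h_n(x,0)\,dx\Big|\lesssim\|h_n(\cdot,0)\|_{\dot H^{-s}}\lesssim\ell^{s+\frac12}.
\]
Averaging \eqref{test} over $[0,\ell^{3/2}]$ now gives
\[
\ell^{2a}\lesssim\ell^{s-1}+\ell^{\frac32}.
\]
Since $2a<s-1<1$, this is false for large $n$.
\end{proof}

\end{document}
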